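\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\title{Domains of ergodicity for surface group representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\X}{\mathbb{X}(\Gamma,G)}
\newcommand{\Xd}{\mathbb{X}_{\mathrm{D}}(\Gamma,G)}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
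\newcommand{\cT}{\mathcal{T}}

\begin{document}

\begin{abstract}
Let $S$ be a closed oriented surface of genus at least three and let $G$ be a connected semisimple Lie group with trivial center. We prove that the character variety contains domains of ergodicity: open sets on which the mapping class group acts minimally, with the symplectic volume as its only invariant Radon measure up to scale. Every representation that kills a nonseparating simple closed curve and has dense image on its complement lies in such a domain. Every representation with dense image lies in one after passing to a finite cover, and two such representations can be placed in the same domain exactly when their obstruction classes agree modulo torsion.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $\Gamma$ be the fundamental group of a closed oriented surface $S$ of genus $g\ge2$, and let $G$ be a nontrivial connected semisimple Lie group with trivial center. This paper concerns the action of the mapping class group $\Mod(S)\subset\Out(\Gamma)$ on
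\[
\X=\Hom(\Gamma,G)/G.
\]
Two opposite kinds of behavior are known. The action is properly discontinuous on the Anosov representations (Labourie \cite{Labourie}, Guichard--Wienhard \cite{GW}). If $G$ is compact, it is ergodic on each connected component (Goldman \cite{GoldmanErg}, Pickrell--Xia \cite{PX}). Goldman \cite{GoldmanSurvey} conjectured that for $\PSL_2(\R)$ and $\PSL_2(\C)$ the action becomes ergodic once the Anosov representations are removed.

Domains of discontinuity can now be constructed for every $G$, and Canary, Lee and Stover \cite{CLS} did so for every one-ended, torsion-free hyperbolic group. The ergodic side has had no general theory. For noncompact simple $G$ other than $\PSL_2(\R)$, we know of no earlier result producing a subset of $\X$ of positive measure on which $\Mod(S)$ acts ergodically.

In this paper we construct open sets of this kind for every $G$. Let $\Xd\subset\X$ be the open set of representations with dense image. It is a manifold with a $\Mod(S)$-invariant symplectic form. A \emph{domain of ergodicity} is a nonempty, open, invariant subset $\cE$ of $\Xd$ such that
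\begin{enumerate}
\item every orbit in $\cE$ is dense in $\cE$, and
\item every invariant Radon measure on $\cE$ is a multiple of the symplectic volume.
\end{enumerate}
By (2), the action on $\cE$ is ergodic. By (1), two domains of ergodicity are either equal or disjoint, so each is automatically maximal.

We call $\rho:\Gamma\to G$ \emph{redundant} if it kills a nonseparating simple closed curve $a$ and $\rho(\pi_1(S\smallsetminus a))$ is dense in $G$. Redundant representations exist whenever $g\ge3$.

\begin{Theorem}\label{thm:main}
Let $S$ have genus at least three and let $G$ be a connected semisimple Lie group with trivial center. Then every redundant representation lies in a domain of ergodicity.
\end{Theorem}

Redundancy is a very special condition, but the resulting domains are large. Up to finite covers they contain all representations with dense image, and only the obstruction class $o(\rho)\in\pi_1(G)$ distinguishes between them.

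\begin{Theorem}\label{thm:virtual}
Let $g\ge2$ and suppose that $\rho_1,\rho_2:\Gamma\to G$ have dense image. Then the following are equivalent:
\begin{enumerate}
\item $o(\rho_1)-o(\rho_2)$ has finite order;
\item there is a finite index subgroup $\Gamma'$ of $\Gamma$ such that $\rho_1|_{\Gamma'}$ and $\rho_2|_{\Gamma'}$ lie in the same domain of ergodicity in $\mathbb X(\Gamma',G)$.
\end{enumerate}
In particular, every representation with dense image virtually lies in a domain of ergodicity.
\end{Theorem}

If $G$ is simple, a Zariski dense subgroup is either discrete or dense. Moreover, condition (1) is vacuous unless $G$ is Hermitian, when it says that the Toledo invariants agree. So, for Zariski dense representations, discreteness and the Toledo invariant are the only obstructions that persist in all finite covers.

In large genus one can do without covers.

\begin{Theorem}\label{thm:large}
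Let $Q\subset G$ be compact and let $D\subset G^2$ be a compact set of pairs, each generating a dense subgroup. There exists $g_0$ with the following property. If $g\ge g_0$, every representation that takes the standard generators of $\Gamma$ into $Q$ and the first pair of them into $D$ lies in a domain of ergodicity. Two such representations lie in the same domain if and only if they have the same obstruction class.
\end{Theorem}

The classical proofs of ergodicity use Dehn twists about curves with elliptic holonomy. If $G$ is complex, almost no representation has such a curve, so we need another mechanism. We slide one foot of a handle with nearly trivial holonomy along loops in the rest of the surface. In suitable coordinates, some of these slides are close to the identity. Their iterated commutators approximate translations at every small scale, and products of these carry a small ball about any nearby point to a small ball about a fixed base point, with bounded distortion. Minimality and uniqueness of the invariant measure follow. The main difficulty is that the slides barely move the representation of the rest of the surface. We recover those directions from Poincar\'e duality and the vanishing of $H^1(G,\fg)$.

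We do not prove Goldman's conjecture for $\PSL_2(\C)$ on a fixed surface. Section \ref{sec:ex} explains what is missing.

\medskip\noindent
\emph{Historical remarks:} Theorem \ref{thm:main} is modelled on the theorem of Gelander and Minsky \cite{GM} that $\Aut(F_n)$ acts minimally and ergodically on the redundant representations of a free group of rank $n\ge3$, and we have borrowed their terminology. A Nielsen move changes one generator and fixes the others. A handle slide does this only on a subvariety of positive codimension, which is why their argument does not transfer. Previte and Xia \cite{PreviteXia} proved density of orbits for $\mathrm{SU}(2)$. For $\PSL_2(\R)$, ergodicity was established on various components by March\'e--Wolff \cite{MW}, Lin \cite{Lin} and Wan \cite{Wan}. Theorem \ref{thm:large} is an analogue for Lie groups of the classification of surjections onto a finite group in large genus, due to Livingston \cite{Livingston} and Dunfield--Thurston \cite{DT}. Our use of stabilization and of the pigeonhole principle comes from their work.

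The contraction of commutators of analytic maps near the identity is due to Ghys \cite{Ghys}. Loray and Rebelo \cite{LR} combined it with a contracting fixed point, which a volume preserving action cannot have, to prove minimality and ergodicity of foliations. Rebelo and Roeder \cite{RR} applied it to character varieties of the four-holed sphere. Our passage from one scale to the next follows the idea of the Solovay--Kitaev theorem \cite{DN}. Deducing ergodicity from maps with bounded distortion on small balls is a familiar method; see Fakhari--Nassiri--Rajabzadeh \cite{FNR}.

\medskip\noindent
\emph{Outline of the paper:} Section \ref{sec:dense} collects facts about dense representations and handle slides. In Section \ref{sec:tangent} we state our criterion for local ergodicity and introduce the tangent group of an action. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}. Section \ref{sec:stab} compares different domains by stabilization, and Section \ref{sec:covers} proves Theorems \ref{thm:virtual} and \ref{thm:large}. Section \ref{sec:ex} contains examples. The criterion itself is proved in the appendix.

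\section{Dense representations}\label{sec:dense}

We will work with surfaces with one boundary component, and regard representations of a closed surface as those with trivial boundary holonomy.

\subsection{Definitions}

Let $Y_h$ be a compact oriented surface of genus $h$ with one boundary component. Its fundamental group $\pi_h$, based on the boundary, is free on $a_1,b_1,\ldots,a_h,b_h$. The boundary is $\partial=\prod[a_i,b_i]$, where $[a,b]=aba^{-1}b^{-1}$. We identify $\Mod(Y_h)$ with the group of automorphisms of $\pi_h$ fixing $\partial$.

A \emph{tuple of genus $h$} is an element $\sigma$ of $\Hom(\pi_h,G)=G^{2h}$. Put $\mu(\sigma)=\sigma(\partial)$. The group $\Mod(Y_h)$ acts on tuples by precomposition and preserves $\mu$. A tuple is \emph{dense} if its image is dense, and \emph{closed} if $\mu(\sigma)=1$. Standard generators identify $\Hom(\Gamma,G)$ with the set of closed tuples of genus $g$, and $\Mod(Y_g)$ acts on $\X$ through its surjection onto $\Mod(S)$. The obstruction class $o(\sigma)\in\pi_1(G)$ of a closed tuple is the product of the commutators of lifts of its entries to the universal cover of $G$. It is locally constant and $\Mod(Y_h)$-invariant.

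We write $\sigma\sigma'$ for the concatenation of tuples. A mapping class of a consecutive subtuple extends by the identity to the whole tuple. Interchanging two subsurfaces shows that
\begin{equation}\label{eq:braid}
\sigma\sigma'\quad\text{and}\quad\sigma'\,\bigl(\mu(\sigma')^{-1}\sigma\mu(\sigma')\bigr)
\end{equation}
lie in the same orbit. In particular, a closed subtuple can be moved anywhere without changing any entry.

A tuple is \emph{redundant} if its orbit contains a tuple $(1,y)\sigma$ with $y\in G$ and $\sigma$ dense. For closed tuples this agrees with the definition in the introduction, since $\Mod(S)$ is transitive on nonseparating curves.

\subsection{Basic properties}

The following facts are standard. See Breuillard--Gelander \cite{BG} for (1) and Goldman \cite{GoldmanSymp} for (2). Part (3) is Poincar\'e--Lefschetz duality with respect to the Killing form.

\begin{Proposition}\label{prop:standard}
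\leavevmode
\begin{enumerate}
\item The dense tuples form a nonempty open subset of $G^{2h}$ for every $h\ge1$.
\item The map $\mu$ is a submersion at every dense tuple. The group $G$ acts freely and properly on dense tuples by conjugation, and $\Xd$ is a manifold with a $\Mod(S)$-invariant symplectic form.
\item At a dense tuple $\sigma$, the fiber of $\mu$ has tangent space $H^1(Y_h,\partial Y_h;\fg_\sigma)$ and cotangent space $H^1(\pi_h,\fg_\sigma)$. These identifications are continuous in $\sigma$. A mapping class $\phi$ takes the covector $[u]$ at $\sigma$ to the covector $[u\circ\phi]$ at $\sigma\circ\phi$.
\end{enumerate}
\end{Proposition}

Here $\fg_\sigma$ is the Lie algebra of $G$ with the action $\Ad\circ\sigma$. A map $u:\pi_h\to\fg$ is a cocycle exactly when $(u,\sigma)$ is a homomorphism to $\fg\rtimes G$.

\begin{Lemma}\label{lem:cocycle}
Let $\sigma$ be a dense tuple and let $u\in Z^1(\pi_h,\fg_\sigma)$. If $u$ is bounded on $\sigma^{-1}(O)$ for some open neighborhood $O$ of $1\in G$, then $u$ is a coboundary.
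\end{Lemma}

\begin{proof}
Let $H$ be the closure of the image of $(u,\sigma)$. The $\fg$-coordinate is bounded on $H\cap(\fg\times O)$. So the group $H\cap\fg$ is trivial and, as $\sigma$ is dense, the projection of $H$ to $G$ contains $O$. Therefore $H\to G$ is an isomorphism of Lie groups, and $H$ is the graph of a smooth cocycle $G\to\fg$. This cocycle is a coboundary by Whitehead's lemma.
\end{proof}

\subsection{Handle slides}

Let $h\ge2$, write $a=a_1$ and $b=b_1$, and let $\pi'$ be the subgroup generated by $a_2,b_2,\ldots,a_h,b_h$.

\begin{Lemma}\label{lem:slides}
For every $\gamma\in\pi'$ there exist $P_\gamma,H_\gamma\in\Mod(Y_h)$ and $\gamma_1,\gamma_2\in\pi_h$ with the following properties.
\begin{enumerate}
\item $P_\gamma(a)=a$ and $P_\gamma(b)=\gamma_1b$. Modulo the normal closure of $a$, we have $\gamma_1\equiv\gamma$ and $P_\gamma$ is the identity on $\pi'$.
\item $H_\gamma$ conjugates $a$ and $b$ by $\gamma_2$. Modulo the normal closure of $[a,b]$, we have $\gamma_2\equiv\gamma$ and $H_\gamma$ is the identity on $\pi'$.
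\end{enumerate}
\end{Lemma}

\begin{proof}
Remove a disk from $Y_{h-1}$. The result has fundamental group $\langle z\rangle*\pi'$, where $z$ encircles the hole and the outer boundary is $z\prod_{i\ge2}[a_i,b_i]$. Dragging the hole around a loop (see \cite[Sec.\ 4.2]{FM}) gives a homeomorphism that fixes both boundary components and is isotopic to the identity once the hole is filled. For a suitable loop, it prefixes the path from the base point to the hole by an element congruent to $\gamma$ modulo $z$. Embed this surface in $Y_h$, with $z=ba^{-1}b^{-1}$ for (1) and $z=[a,b]$ for (2), and extend by the identity.
\end{proof}

\section{The tangent group}\label{sec:tangent}

In this section, $\Lambda$ is a group of biholomorphisms of a complex manifold that preserves a set of \emph{real points}. We fix a holomorphic chart in which the real points correspond to $\R^d\subset\C^d$. Let $B(y,R)$ be the open Euclidean ball in $\C^d$ and put $B(R)=B(0,R)$. We assume that the chart contains $B(2)$. An element of $\Lambda$ is \emph{defined on} a subset of the chart if it maps that subset into the chart.

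Let $N\subset\R^d$ be spanned by $n\ge1$ coordinate vectors $e_1,\ldots,e_n$. Let $\Lambda_0\subset\Lambda$ be a subgroup whose elements take points of $N$ to points of $N$ wherever they are defined. The following is proved in the appendix.

\begin{Theorem}\label{thm:descent}
Let $X_1,\ldots,X_m$ be real $d\times d$ matrices with $\sum_jX_jN=N$. For every sufficiently small $\lambda>0$ there exist $r_0>0$ and $\theta\in(0,32^{-2})$, depending only on $\lambda$, $N$ and the $X_j$, with the following property. Put $r_k=\theta^kr_0$ and $R_k=32^{-k}/2$. Suppose that $h_1,\ldots,h_m,g_1,\ldots,g_n\in\Lambda_0$ are defined on $B(1)$ and satisfy
\begin{equation}\label{eq:seed}
|h_j(z)-e^{\lambda X_j}z|<\lambda^5\quad\text{and}\quad|g_i(z)-z-\lambda^4e_i|<\lambda^5
\end{equation}
there. Then for each $l\ge0$ and each $y\in N$ with $|y|\le r_l$, there is a sequence $\{\Phi_k\}_{k\ge l}$ in $\Lambda_0$ such that
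\begin{enumerate}
\item $\Phi_k$ is defined on $B(y,R_k)$ and $\|D\Phi_k-I\|\le2^{-l}/4$ there,
\item $|\Phi_k(y)|\le r_k$, and
\item $D\Phi_k(y)$ converges as $k\to\infty$.
\end{enumerate}
\end{Theorem}

The point is that $r_k$ is much smaller than $R_k$. When $N=\R^d$ this gives a criterion for ergodicity.

\begin{Corollary}\label{cor:local}
Suppose that the hypotheses of Theorem \ref{thm:descent} hold with $N=\R^d$, and let $U=B(r_0)\cap\R^d$. Then
\begin{enumerate}
\item the closure of every $\Lambda$-orbit meeting $U$ contains $U$,
\item every invariant Borel set is Lebesgue null or conull in $U$, and
\item every invariant Borel measure that is locally finite on $U$ is absolutely continuous on $U$.
\end{enumerate}
\end{Corollary}

\begin{proof}
In this proof all balls are real. Given $y\in U$, let $\Phi_k^y$ be the maps provided by Theorem \ref{thm:descent} with $l=0$. They multiply distances in $B(y,R_k)$ by a factor between $3/4$ and $5/4$. Since $r_k/R_k\to0$, for all large $k$ and all $y\in U$ we have
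\begin{equation}\label{eq:balls}
\Phi_k^y\bigl(B(y,R_k/10)\bigr)\subset B(R_k/4)\subset\Phi_k^y\bigl(B(y,R_k/2)\bigr).
\end{equation}
So, for any $y'\in U$, the orbit of $y$ meets $B(y',R_k/2)$. This proves (1).

If an invariant set has a Lebesgue density point in $U$, then by \eqref{eq:balls} its proportion in $B(R_k/4)$ tends to $1$. This cannot hold for both a set and its complement, which proves (2).

Let $\nu$ be as in (3) and put $m_k=\nu(B(R_k/4))$. By \eqref{eq:balls},
\[
\nu(B(y,R_k/10))\le m_k\le\nu(B(y,R_k/2))
\]
for all $y\in U$. Packing $B(r_0/2)$ with disjoint balls of radius $R_k/2$, we see from the second inequality that $m_k=O(R_k^d)$. The first inequality then bounds $\nu|_U$ by a multiple of Lebesgue measure.
\end{proof}

We will verify \eqref{eq:seed} by magnifying the action at the origin.

\begin{Definition}
The \emph{tangent group} $\cT$ is the set of affine automorphisms $A$ of $\R^d$ for which there exist elements $g_s\in\Lambda$, one for every $s>0$, such that $s^{-1}g_s(sz)\to A(z)$ uniformly on compact subsets of $\C^d$ as $s\to0$.
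\end{Definition}

Since all scales $s$ are required, $\cT$ is a group. A diagonal argument shows that it is closed. It contains the derivative of every element of $\Lambda$ fixing $0$, and it is natural under real linear changes of chart.

\begin{Lemma}\label{lem:tangent}
Suppose that the hypotheses of Theorem \ref{thm:descent} hold.
\begin{enumerate}
\item $\cT$ contains the translations by $N$.
\item Let $P\in\Lambda$ take $0$ to a point $y\in N$ with $|y|\le r_0$, and let $\{\Phi_k\}$ be the sequence associated with $y$ and $l=0$. Then $\cT$ contains $\lim_kD(\Phi_kP)(0)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $w\in N$ be nonzero. For small $s$, put $y=-sw$ and let $l$ be the largest integer with $|y|\le r_l$. Then $s$ is comparable to $r_l$. Hence $r_{2l}/s\to0$ and, since $\theta<32^{-2}$, $R_{2l}/s\to\infty$. Taking $g_s=\Phi_{2l}$, we get $s^{-1}g_s(sz)\to z+w$.

For (2), choose $k$ with $100^{-k-1}<s\le100^{-k}$ and let $g_s=\Phi_kP$. Then $g_s(0)/s\to0$ and $s/R_k\to0$. By Cauchy's estimates, $D\Phi_k$ varies by $O(s/R_k)$ on a ball of radius $O(s)$ about $y$. So the rescaled maps converge to the stated linear map, which is invertible.
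\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

We prove a version of Theorem \ref{thm:main} that allows nontrivial boundary holonomy and is locally uniform in it. This uniformity is needed in Section \ref{sec:covers}.

\begin{Theorem}\label{thm:relative}
Every redundant tuple of genus $h\ge2$ has a neighborhood $U\subset G^{2h}$, consisting of dense tuples, such that for every $c\in G$ the three conclusions of Corollary \ref{cor:local} hold for the action of $\Mod(Y_h)$ on $\mu^{-1}(c)$ and the subset $U\cap\mu^{-1}(c)$.
\end{Theorem}

The set of tuples having such a neighborhood is open and invariant. The slide $P_\gamma$ takes $(1,y)\sigma$ to $(1,\sigma(\gamma)y)\sigma$. So, when $\sigma$ is dense, the closure of the orbit of $(1,y)\sigma$ contains
\[
x=(1,1)\sigma,
\]
and it suffices to treat $x$.

The group $\Lambda=\Mod(Y_h)$ acts holomorphically on $G_\C^{2h}$, where $G_\C$ is the adjoint group of $\fg\otimes\C$. By Proposition \ref{prop:standard}, we can complete $\mu$ to a system of holomorphic coordinates $(\mu,v)$ on $G_\C^{2h-2}$ near $\sigma$, with $v$ real on real points and $v(\sigma)=0$. Then
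\[
\alpha=\log\rho(a),\qquad\beta=\log\rho(b),\qquad v=v(\rho|_{\pi'}),\qquad c=\mu(\rho)
\]
are coordinates on $G_\C^{2h}$ near $x$, and $(\alpha,\beta,v)\in\C^d$ is a chart on each nearby fiber of $\mu$. We work in the fiber through $x$ until the last step.

Let $\cT$ be the tangent group at $x$ and let $\cL=\cT\cap\mathrm{GL}_d(\R)$. Consider the real subspaces
\[
N=\{(0,\beta,0)\}\quad\subset\quad W=\{(\alpha,\beta,0)\}.
\]
The points of $N$ in the chart are the tuples $(1,y)\sigma$ with $y\in G$. Let $\Lambda_0$ be the group generated by the $P_\gamma$ and $H_\gamma$. By Lemma \ref{lem:slides} it has the following property, which shows in particular that it preserves $N$:
\begin{itemize}
\item[($*$)] if a homomorphism from $\pi_h$ to any group kills $a$, then precomposing it with an element of $\Lambda_0$ changes its value only on the generator $b$.
\end{itemize}

\begin{Lemma}\label{lem:firstlevel}
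After a linear change of chart, $\Lambda_0$ and $N$ satisfy the hypotheses of Theorem \ref{thm:descent}.
\end{Lemma}

\begin{proof}
Let $e_1,\ldots,e_n$ be a basis of $\fg\cong N$ and put $X_j=(\ad e_j,\ad e_j,0)$. Then $\sum X_jN=N$, since $\fg=[\fg,\fg]$. Fix $\lambda$ as in Theorem \ref{thm:descent}.

We use the chart $(\alpha/\tau^2,\beta/\epsilon,v/\tau)$. Fix a small $\epsilon$ and let $\tau\to0$. By ($*$), a fixed element of $\Lambda_0$ changes the original coordinate $v$ by $O(|\alpha|)=O(\tau^2)$ on the new unit ball. Together with Lemma \ref{lem:slides}, this shows that, for $\sigma(\gamma)$ near $1$, the maps $P_\gamma$ and $H_\gamma$ converge uniformly on the unit ball to
\begin{align*}
(\alpha,\beta,v)&\mapsto\bigl(\alpha,\ \epsilon^{-1}\log(\sigma(\gamma)\exp(\epsilon\beta)),\ v\bigr)\quad\text{and}\\
(\alpha,\beta,v)&\mapsto\bigl(\Ad\sigma(\gamma)\alpha,\ \Ad\sigma(\gamma)\beta,\ v\bigr).
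\end{align*}
If $\sigma(\gamma)$ is replaced by $\exp(\lambda e_j)$, the second map is $e^{\lambda X_j}$. If it is replaced by $\exp(\epsilon\lambda^4e_i)$, the first map tends to translation by $\lambda^4e_i$ as $\epsilon\to0$. We therefore obtain \eqref{eq:seed} by first taking $\epsilon$ small, then approximating these $2n$ elements of $G$ by elements of the dense group $\sigma(\pi')$, and finally taking $\tau$ small.
\end{proof}

The next lemma lets us pass from the handle to the rest of the surface.

\begin{Lemma}\label{lem:irreducible}
The only $\cL$-invariant subspace of $\R^d$ containing $W$ is $\R^d$.
\end{Lemma}

\begin{proof}
Let $E$ be such a subspace and let $\omega=[u]\in H^1(\pi_h,\fg_x)$ be a covector annihilating $E$. We show that $\omega=0$.

Let $T\subset Y_h$ be the one-holed torus carrying $a$ and $b$. The map $\rho\mapsto\rho([a,b])$ has zero derivative at $x$, so $W$ consists of the cocycles vanishing on $\pi'$. Thus $W$ is the image of $H^1(T,\partial T;\fg)$ in $H^1(Y_h,\partial Y_h;\fg_x)$. By duality, a covector at $x$ annihilates $W$ if and only if its restriction to $H^1(T;\fg)=\Hom(\pi_1(T),\fg)$ vanishes. In particular, $u(a)=u(b)=0$.

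Given $\xi\in\fg$ and $y\in G$, let $\omega(\xi,y)$ be the covector at $(1,y)\sigma$ represented by the cocycle that agrees with $u$ on $\pi'$, vanishes on $a$ and takes $b$ to $\xi$. Then $\omega=\omega(0,1)$. Since $\sigma$ is dense, a coboundary vanishing on $\pi'$ is zero. So $\xi\mapsto\omega(\xi,y)$ is an injective affine map, which depends continuously on $y$. By ($*$), applied to homomorphisms into $\fg\rtimes G$, the group $\Lambda_0$ permutes these covectors.

Let $O$ be the neighborhood of $1\in G$ corresponding to $N\cap B(r_0)$ in the chart of Lemma \ref{lem:firstlevel}. Suppose that $\gamma\in\pi'$ and $\sigma(\gamma)\in O$. Then $P_\gamma$ takes $\omega$ to $\omega(u(\gamma),\sigma(\gamma))$. Apply Lemma \ref{lem:tangent}(2) to $P_\gamma$, obtaining $\Phi_k\in\Lambda_0$ and
\[
A=\lim_kD(\Phi_kP_\gamma)(0)\in\cL.
\]
The map $\Phi_kP_\gamma$ takes $\omega$ to a covector $\omega(\xi_k,y_k)$ with $y_k\to1$, and these covectors converge to $\omega\circ A^{-1}$. Hence $\omega\circ A^{-1}=\omega(\xi,1)$ for some $\xi$. This covector annihilates $AE=E\supset W$, so $\xi=0$.

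We have shown that the images of $\omega(u(\gamma),\sigma(\gamma))$ under $\Phi_k$ converge to $\omega$. Since $\|D\Phi_k\|\le5/4$, it follows that
\[
|\omega(u(\gamma),\sigma(\gamma))|\le\tfrac54|\omega|.
\]
Therefore $u$ is bounded on $\sigma^{-1}(O)$. By Lemma \ref{lem:cocycle}, $u|_{\pi'}$ is a coboundary. Both $u$ and every coboundary vanish on $a$ and $b$, so $u$ is a coboundary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:relative}]
Let $Z$ be the largest subspace of $\R^d$ whose translations lie in $\cT$. It is $\cL$-invariant, and it contains $N$ by Lemmas \ref{lem:firstlevel} and \ref{lem:tangent}(1). The Dehn twist $a\mapsto ab$ fixes $x$ and has derivative $(\alpha,\beta,v)\mapsto(\alpha+\beta,\beta,v)$. So $Z\supset W$, and $Z=\R^d$ by Lemma \ref{lem:irreducible}.

Each $H_\gamma$ fixes $x$, and by Lemma \ref{lem:slides}(2) its derivative there is $(\Ad\sigma(\gamma),\Ad\sigma(\gamma),I)$. Since $\cL$ is closed, it contains $(\Ad y,\Ad y,I)$ for every $y\in G$. Let $X_1,\ldots,X_m$ be a basis of the Lie algebra of $\cL$. The subspace $\sum X_j\R^d$ is $\cL$-invariant and contains $W$, so it too equals $\R^d$.

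We now apply Theorem \ref{thm:descent} a second time, with these matrices and with $\R^d$ and $\Lambda$ in place of $N$ and $\Lambda_0$. Fix a suitable $\lambda$. The maps $e^{\lambda X_j}$ and all translations lie in $\cT$. So, after magnifying the chart, there are elements of $\Lambda$ satisfying \eqref{eq:seed} on the closed unit ball. There are finitely many of them and they act continuously on $G_\C^{2h}$. Hence they also satisfy \eqref{eq:seed} in the fiber over each $c\in G$ sufficiently near $\mu(x)$. Corollary \ref{cor:local} applies to all of these fibers with the same $r_0$, and we let $U$ be the union of the resulting balls.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\rho$ be a redundant closed tuple and let $U$ be given by Theorem \ref{thm:relative}. Let $\cE$ be the union of the $\Mod(S)$-translates of the image of $U\cap\mu^{-1}(1)$ in $\Xd$. This is an open invariant set containing $\rho$. By the first two conclusions of Corollary \ref{cor:local}, the action on $\cE$ is minimal and is ergodic with respect to the symplectic volume.

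Let $\nu$ be an invariant Radon measure on $\cE$. The preimage of $\cE$ in $\Hom(\Gamma,G)$ is a principal $G$-bundle on which $\Mod(Y_g)$ acts by bundle automorphisms. Since $G$ is unimodular, $\nu$ and Haar measure on the fibers define an invariant Radon measure on this preimage. By the third conclusion, that measure is absolutely continuous, and hence so is $\nu$. The density of $\nu$ with respect to the symplectic volume is invariant, so it is constant.
\end{proof}

\section{Stabilization}\label{sec:stab}

In this section we give a condition for two representations to lie in the same domain of ergodicity.

Write $\sigma\approx\sigma'$ if the tuples $\sigma$ and $\sigma'$ are related by a finite sequence of mapping classes and paths in a fiber of $\mu$. This relation is compatible with concatenation. Let $\iota=(1,1)$, and let $\bar\sigma$ denote $\sigma$ written in reverse order, so that $\mu(\bar\sigma)=\mu(\sigma)^{-1}$. Since $G$ is connected, $\bar\sigma\sigma\approx\iota^{2h}$ when $\sigma$ has genus $h$. Fix a dense pair $\sigma_0$ and put $\zeta=\bar\sigma_0\sigma_0$. Then $\zeta$ is closed and dense, and $\zeta\approx\iota^2$.

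\begin{Lemma}\label{lem:same}
\leavevmode
\begin{enumerate}
\item If the orbit closure of a closed tuple meets a domain of ergodicity, then the tuple lies in that domain.
\item A path of redundant closed tuples lies in a single domain of ergodicity. In particular, if $\delta$ is dense, $\delta\sigma$ is closed and $\sigma\approx\sigma'$, then $(1,y)\delta\sigma$ and $\iota\delta\sigma'$ lie in the same domain for all $y\in G$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The domains are open, invariant and pairwise disjoint. By Theorem \ref{thm:main} they cover the redundant closed tuples.
\end{proof}

For a closed tuple $\sigma$, let $\cE(\sigma)$ be the domain of ergodicity containing $\iota\zeta\sigma$. By Lemma \ref{lem:same}, it depends only on the $\approx$-class of $\sigma$.

\begin{Lemma}\label{lem:stab}
For every $h$ there exists $k$ such that $\iota^k\sigma\approx\iota^k\sigma'$ whenever $\sigma$ and $\sigma'$ are closed tuples of genus $h$ with $o(\sigma)=o(\sigma')$.
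\end{Lemma}

\begin{proof}
Join $\sigma$ to $\sigma'$ by a path $\sigma_t$ in $G^{2h}$. The loop $\mu(\sigma_t)$ lifts to a path from $o(\sigma)$ to $o(\sigma')$ in the universal cover, so it is null-homotopic. Since $\mu$ is a submersion at $\zeta$, it has a continuous section through $\zeta$ over a neighborhood $O$ of $1$. Subdividing a null-homotopy, we write the loop $\mu(\sigma_t)^{-1}$ as a pointwise product of $j$ based loops in $O$. Lifting each of them by the section gives a loop of tuples $\tau_t$, based at $\zeta^j$, such that $\tau_t\sigma_t$ is closed. Therefore $\iota^{2j}\sigma\approx\iota^{2j}\sigma'$.

The closed tuples of genus $h$ form a semialgebraic set, which has finitely many path components. So $j$ can be bounded in terms of $h$.
\end{proof}

In fact, the number of handles needed grows sublinearly in the genus.

\begin{Proposition}\label{prop:stab}
For every $\epsilon>0$ there exists $k$ with the following property. If $\sigma$ and $\sigma'$ are closed tuples of any genus $h$ with $o(\sigma)=o(\sigma')$, then $\iota^m\sigma\approx\iota^m\sigma'$ for all $m\ge\epsilon h+k$.
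\end{Proposition}

\begin{proof}
We first note that there exists $\ell$ such that every element of $G$ is a product of $\ell$ commutators. Products of two commutators fill a neighborhood of $1$, so commutator length is bounded on compact sets. Now use the Cartan decomposition $G=K\exp(\mathfrak a)K$. Every element of $\exp(\mathfrak a)$ is a commutator, because a Coxeter element of the Weyl group fixes no nonzero vector of $\mathfrak a$.

Choose an integer $h_0\ge2\ell/\epsilon$. Write $\sigma=\sigma_1\cdots\sigma_n$, where each $\sigma_i$ has genus at most $h_0$ and $n\le h/h_0+1$. Choose tuples $\tau_i$ of genus $\ell$ with $\mu(\tau_i)=\mu(\sigma_1\cdots\sigma_i)$ and $\tau_0=\tau_n=\iota^\ell$. The tuples $\beta_i=\tau_{i-1}\sigma_i\bar\tau_i$ are closed. Since $\bar\tau_i\tau_i\approx\iota^{2\ell}$, we have
\[
\iota^{2\ell n}\sigma\approx\beta_1\cdots\beta_n.
\]
Cutting $\sigma'$ in the same places, we get $\iota^{2\ell n}\sigma'\approx\beta'_1\cdots\beta'_n$.

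The classes $o(\beta_i)-o(\beta_i')$ sum to zero and lie in a finite subset of $\pi_1(G)$ depending only on $h_0$. By Dickson's lemma, there are only finitely many minimal nonempty multisets of elements of this subset with sum zero. So the indices can be partitioned into sets of bounded size, on each of which the sum is zero. Closed tuples can be reordered freely. We may therefore apply Lemma \ref{lem:stab} to these sets one at a time, reusing the same $k_0$ trivial handles, where $k_0$ depends only on $h_0$. This gives $\iota^{2\ell n+k_0}\sigma\approx\iota^{2\ell n+k_0}\sigma'$, and we take $k=2\ell+k_0$.
\end{proof}

\section{Finite covers and large genus}\label{sec:covers}

By minimality, $o$ is constant on each domain of ergodicity. Also, $o(\rho|_{\Gamma'})=[\Gamma:\Gamma']\,o(\rho)$. So the conditions on $o$ in Theorems \ref{thm:virtual} and \ref{thm:large} are necessary. For the remaining assertions we use Theorem \ref{thm:relative} to make a definite proportion of the handles trivial, and then apply Proposition \ref{prop:stab}.

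\subsection{Finite covers}

Fix a hyperbolic metric on $S$, so that $\Gamma$ acts on $\mathbb H^2$ and on its boundary circle $S^1$.

\begin{Lemma}\label{lem:pingpong}
Suppose that $\rho:\Gamma\to G$ has dense image. Given a nonempty open set $O\subset G$ and nonempty open arcs $I,J\subset S^1$, there exists $\gamma\in\Gamma$ with $\rho(\gamma)\in O$ and $\gamma(S^1\smallsetminus I)\subset J$.
\end{Lemma}

\begin{proof}
Fix $z\in\mathbb H^2$. Let $\Sigma\subset S^1\times S^1$ be the set of limits of $(\gamma_nz,\gamma_n^{-1}z)$ along sequences with $\rho(\gamma_n)\to1$. It is nonempty, closed and invariant under the diagonal action of $\Gamma$. If such a sequence has limit $(p,q)$, then $\gamma_n\to p$ locally uniformly away from $q$. Multiplying two sequences, we see that if $(p,q),(p',q')\in\Sigma$ and $q\ne p'$, then $(p,q')\in\Sigma$.

Fix $(p,q)\in\Sigma$. Then $(p,\delta q)\in\Sigma$ for all $\delta\in\Gamma$ with $\delta p\ne q$. The excluded elements $\delta$ form at most one coset of a cyclic group, so the remaining points $\delta q$ are dense in $S^1$. Hence $\Sigma\supset\{p\}\times S^1$, and $\Sigma=S^1\times S^1$ by invariance.

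Finally, choose $\delta$ with $\rho(\delta)\in O$ and a sequence $\gamma_n$ as above with limit in $\delta^{-1}J\times I$. Then $\gamma=\delta\gamma_n$ has the required properties for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:virtual}]
Suppose that (1) holds. Apply Theorem \ref{thm:relative} to the tuple $\iota\zeta\zeta$ of genus five. Since $\mu$ is a submersion at $\zeta$, this tuple has a product neighborhood $U'$ such that the orbit closure of each tuple in $U'$ contains a tuple of the form $\iota\zeta\zeta'$.

Regard $Y_{10}$ as a disk with twenty bands whose cores are the standard generators. Choose forty arcs in $S^1$ with disjoint closures, in the cyclic order of the ends of the bands. By Lemma \ref{lem:pingpong}, we can pair these arcs by elements of $\Gamma$ so that the first ten have $\rho_1$-values forming a tuple in $U'$ and the last ten have $\rho_2$-values forming a tuple in $U'$. By ping-pong, they are standard generators of a Schottky group whose quotient has compact core $Y_{10}$.

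Scott's theorem \cite{Scott} states that a compact subsurface of the cover of $S$ associated with a finitely generated subgroup embeds in an intermediate finite cover. Let $S_1$ be such a cover for $Y_{10}$, and let $g_1$ be its genus. The complement of $Y_{10}$ in $S_1$ has positive genus. So, for every $m$, there is a connected cyclic cover $S_m\to S_1$ of degree $m$ containing $m$ disjoint lifts of $Y_{10}$. Its genus is at most $mg_1$.

In suitable standard generators of $\pi_1(S_m)$, the restriction of $\rho_i$ has $m$ disjoint subtuples, each conjugate into $U'$. Its orbit closure therefore contains a tuple
\[
(\iota\zeta_1)\cdots(\iota\zeta_m)\sigma_i,
\]
where each $\zeta_j$ is conjugate to $\zeta$ and $\sigma_i$ is closed. Since $G$ is connected and $\zeta\approx\iota^2$, Lemma \ref{lem:same} shows that the restriction of $\rho_i$ lies in $\cE(\iota^{3m-3}\sigma_i)$.

Let $m$ be a large multiple of the order of $o(\rho_1)-o(\rho_2)$. Then $o(\sigma_1)=o(\sigma_2)$. Proposition \ref{prop:stab}, with $\epsilon=1/g_1$, gives $\iota^{3m-3}\sigma_1\approx\iota^{3m-3}\sigma_2$. Thus the two domains coincide.
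\end{proof}

\subsection{Large genus}

The source of trivial handles here is the following observation, which is in the spirit of Culler's expression of $[p,q]^3$ as a product of two commutators \cite{Culler}.

\begin{Lemma}\label{lem:three}
For all $p,q\in G$, the orbit of the tuple $(p,q)^3$ of genus three contains a tuple of the form $(1,y)\kappa$.
\end{Lemma}

\begin{proof}
Cutting $Y_3$ along $a_1$, $b_2$ and $a_3$ gives a disk with six holes. Its standard peripheral generators $x_1,\ldots,x_6$ are
\[
a_1,\quad b_1a_1^{-1}b_1^{-1},\quad a_2b_2a_2^{-1},\quad b_2^{-1},\quad a_3,\quad b_3a_3^{-1}b_3^{-1}.
\]
Braid moves produce a standard system beginning with $x_1,x_4,x_6$, and then one beginning with $x_1,\,x_4x_6x_4^{-1}$. So $x_1x_4x_6x_4^{-1}$ is represented by a simple closed curve. This curve is homologous to $a_1-a_3$, hence nonseparating. Its image is $p\,q^{-1}(qp^{-1}q^{-1})q=1$. A mapping class takes it to $a_1$.
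\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:large}]
We claim that there exists $L$ with the following property. If $\delta\in D\cup\{\zeta\}$ and $\kappa\in Q^{2L}$, then the orbit closure of $\delta\kappa$ contains a tuple
\[
\delta'(p,q)^{12}\kappa'
\]
with $\delta'$ dense.

Indeed, by Lemma \ref{lem:three}, the tuples $\delta(p,q)^{12}$ with $\delta\in D\cup\{\zeta\}$ and $p,q\in Q$ form a compact set of redundant tuples. Cover it by finitely many neighborhoods from Theorem \ref{thm:relative}. If $L$ is large, twelve handles of $\kappa$ are as close as we like to a single pair $(p,q)\in Q^2$. By \eqref{eq:braid}, we can move them to the front of $\kappa$ without changing their entries. They form a tuple $\kappa_0$ close to $(p,q)^{12}$. Since $\mu$ is a submersion along the compact set $D\cup\{\zeta\}$, there is a dense tuple $\delta'$ close to $\delta$ with $\mu(\delta'(p,q)^{12})=\mu(\delta\kappa_0)$. For $L$ large, $\delta\kappa_0$ and $\delta'(p,q)^{12}$ lie in a common neighborhood of our cover. The claim follows.

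Now write $\rho=\delta\kappa_1\cdots\kappa_n\tau$, where $\delta\in D$, each $\kappa_j\in Q^{2L}$, and $n=\lfloor(g-1)/L\rfloor\ge1$. Apply the claim to $\delta\kappa_1$, and then apply Lemma \ref{lem:three} four times. By Lemma \ref{lem:same}, $\rho$ lies in a domain of ergodicity, and this domain contains a tuple
\[
\iota^4\delta'\sigma_1\kappa_2\cdots\kappa_n\tau
\]
with $\delta'$ dense. From now on we keep $\delta'$ and one copy of $\iota$ fixed. Replace two other copies of $\iota$ by $\zeta$, move $\zeta$ in front of $\kappa_2$, and repeat the argument for $\zeta\kappa_2$. This uses two trivial handles, produces four, and does not affect $\kappa_3,\ldots,\kappa_n$.

After $n$ steps there are $2n+2$ trivial handles. Hence $\rho\in\cE(\iota^{2n-1}\sigma)$ for a closed tuple $\sigma$ of genus $g-2n-2$ with $o(\sigma)=o(\rho)$. By Proposition \ref{prop:stab} with $\epsilon=1/L$, this domain depends only on $o(\rho)$ once $g$ is large.
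\end{proof}

\section{Examples}\label{sec:ex}

\subsection{Components containing a domain of ergodicity}

For every $G$ and every $g\ge3$, the trivial representation lies in the same component of $\X$ as the redundant representation $\iota\zeta\iota^{g-3}$. Other components are reached by changing one handle.

\begin{Corollary}\label{cor:components}
If $g\ge4$, every torsion element of $\pi_1(G)$ is the obstruction class of a domain of ergodicity. If $G$ is also complex, every connected component of $\X$ contains a domain of ergodicity.
\end{Corollary}

\begin{proof}
Let $K$ be a maximal compact subgroup of $G$. The torsion subgroup of $\pi_1(G)$ is $\pi_1([K,K])$. Every element of the universal cover of $[K,K]$ is a commutator, by Got\^o's theorem \cite{Goto}. So every torsion class is $o(\sigma)$ for a closed tuple $\sigma$ of genus one, and we take $\cE(\iota^{g-4}\sigma)$. When $G$ is complex, $\pi_1(G)$ is finite and $o$ distinguishes the components, by a theorem of Li \cite{Li}.
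\end{proof}

\subsection{Representations into $\PSL_2(\C)$}

Here $\pi_1(G)$ has order two, and Theorem \ref{thm:virtual} gives a virtual form of Goldman's conjecture.

\begin{Corollary}
Suppose that $\rho_1,\rho_2:\Gamma\to\PSL_2(\C)$ are indiscrete and that neither has image in a proper real algebraic subgroup. Then their restrictions to some finite index subgroup lie in the same domain of ergodicity.
\end{Corollary}

For $g\ge4$, Corollary \ref{cor:components} provides a domain of ergodicity in each of the two components of $\mathbb X(\Gamma,\PSL_2(\C))$. The ergodicity conjectured by Goldman, read one component at a time, is therefore equivalent to the assertion that these two open sets have full measure in the complement of quasifuchsian space. We do not know whether they do.

\medskip\noindent
{\bf Remark:} For general $G$, the domains of ergodicity cannot fill the complement of the Anosov representations. They are disjoint from every domain of discontinuity, and domains of discontinuity containing non-Anosov representations were found by Tholozan--Wang \cite{TW}, Remfort-Aurat \cite{Remfort} and Minsky--Wang \cite{MinskyWang}.

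\appendix

\section{Commutators of holomorphic maps near the identity}

In this appendix we prove Theorem \ref{thm:descent}. The idea is that the commutator of a map close to $I+\lambda X$ with a map close to translation by $w$ is close to translation by $\lambda Xw$. This produces translations at a smaller scale. Before repeating the step, we use them to correct the first map so that it fixes the origin more accurately. We begin with two estimates.

\begin{Lemma}\label{lem:product}
Suppose that $f_1,\ldots,f_M\in\Lambda$ are defined on $B(R)$, with $\|Df_i-I\|\le\eta$ there and $|f_i(0)|\le s$. Suppose also that $M\eta\le1/100$ and $Ms\le R/100$. Then, for any signs $\epsilon_i$, the product $f=f_1^{\epsilon_1}\cdots f_M^{\epsilon_M}$ is defined on $B(3R/4)$, moves points of this ball by at most $R/50$, and satisfies
\[
\|Df-I\|\le4M\eta\quad\text{and}\quad\Bigl|f(0)-\sum\epsilon_if_i(0)\Bigr|\le2M^2\eta s.
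\]
\end{Lemma}

\begin{proof}
We have $|f_i(z)-z-f_i(0)|\le\eta|z|$, so $f_i$ moves points by at most $R/(50M)$. By the contraction principle, $f_i^{-1}$ is defined on $B(R-R/(50M))$, moves points by at most the same amount, and satisfies $\|Df_i^{-1}-I\|\le2\eta$. This gives all the assertions except the last. By induction, the successive images of $0$ stay within $2Ms$ of $0$. So the $i$th factor moves the relevant point by $\epsilon_if_i(0)$, up to an error of at most $2M\eta s$.
\end{proof}

\begin{Lemma}\label{lem:commutator}
Suppose that $g,h\in\Lambda$ are defined on $B(R)$ and satisfy
\[
\|Dg-I\|\le\eta,\qquad\|Dh-I\|\le\delta,\qquad\|Dh-I-X\|\le\delta'
\]
there, where $X$ is a matrix and $\eta\le\delta\le1/400$. Suppose also that $|g(0)|,|h(0)|\le\eta R$. Then $f=h^{-1}g^{-1}hg$ is defined on $B(R/4)$, satisfies $\|Df-I\|\le32\delta\eta$ there, and
\[
|f(0)-Xg(0)|\le(\delta'+6\delta^2)|g(0)|+2\eta|h(0)|.
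\]
\end{Lemma}

\begin{proof}
By Lemma \ref{lem:product}, $f$ maps $B(R/2)$ into $B(3R/4)$, where $gh$ is defined and $\|D(gh)-I\|\le3\delta$. Write $\tilde g=g-\mathrm{id}$ and $\tilde h=h-\mathrm{id}$. For $z\in B(R/2)$, put
\[
\Delta(z)=hg(z)-gh(z)=\bigl(\tilde h(gz)-\tilde h(z)\bigr)-\bigl(\tilde g(hz)-\tilde g(z)\bigr).
\]
Then $|\Delta(z)|\le\delta|\tilde g(z)|+\eta|\tilde h(z)|\le4\delta\eta R$. Since $gh(fz)-gh(z)=\Delta(z)$, we have
\[
|f(z)-z-\Delta(z)|\le6\delta|\Delta(z)|.
\]
Thus $|f(z)-z|\le8\delta\eta R$ on $B(R/2)$, and Cauchy's estimate gives the bound on $Df$. The last assertion follows from the displayed inequality at $z=0$ and the estimate $|\Delta(0)-Xg(0)|\le\delta'|g(0)|+\eta|h(0)|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:descent}]
The vectors $X_je_i$ span $N$. So there exist $C\ge\max_j\|X_j\|$ and $\kappa\in(0,1)$ with the following property: if $w_{ji}\in N$ and $|w_{ji}-X_je_i|\le\kappa$, then each $e_q$ can be written as $\sum t_{ji}w_{ji}$, with real coefficients satisfying $\sum|t_{ji}|\le C$. Fix
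\[
p=\min\Bigl\{\frac{\kappa}{2C},\frac1{2n}\Bigr\}\quad\text{and}\quad L=\frac{2mn(C+1)}{p}.
\]
Implied constants below depend only on $N$ and the $X_j$, and $\lambda$ is small in terms of them. Put
\[
\theta=L\lambda,\qquad s_k=\theta^k\lambda^4,\qquad r_k=4ns_k,\qquad\eta_k=2^{-k}\lambda^3.
\]
For small $\lambda$ we have $\theta<32^{-2}$, and $r_k\le\eta_kR_k$ for all $k$.

We show by induction on $k$ that there are $g_i,h_j\in\Lambda_0$, defined on $B(R_k)$, such that
\begin{align}
|g_i(0)-s_ke_i|&\le ps_k,&\|Dg_i-I\|&\le\eta_k,\label{eq:indg}\\
|h_j(0)|&\le r_k,&\|Dh_j-I-\lambda X_j\|&\le(2-2^{-k})\lambda^{3/2}.\label{eq:indh}
\end{align}
For $k=0$ this follows from \eqref{eq:seed} and Cauchy's estimate. Suppose that it holds for $k$.

\smallskip
\emph{Step 1: translations at the next scale.} Apply Lemma \ref{lem:commutator} to $g_i$ and $h_j$, with $\delta=(C+1)\lambda$ and $X=\lambda X_j$. The commutator $f_{ji}$ satisfies $\|Df_{ji}-I\|=O(\lambda\eta_k)$ on $B(R_k/4)$. Moreover, $f_{ji}(0)=\lambda s_kw_{ji}$, where $w_{ji}\in N$ and
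\[
|w_{ji}-X_je_i|\le Cp+O(\lambda^{1/2})\le\kappa.
\]
For each $q$, write $e_q=\sum t_{ji}w_{ji}$ as above, and let $g_q'$ be the product, in any order, of the maps $f_{ji}^{\lfloor Lt_{ji}\rfloor}$. There are $O(1)$ factors. By Lemma \ref{lem:product}, $g'_q$ is defined on $B(R_k/8)$, where $\|Dg_q'-I\|=O(\lambda\eta_k)\le\eta_{k+1}$. Furthermore,
\[
|g_q'(0)-L\lambda s_ke_q|\le\bigl(mn(C+1)+O(\lambda\eta_k)\bigr)\lambda s_k\le pL\lambda s_k.
\]
Since $s_{k+1}=L\lambda s_k$, this is \eqref{eq:indg} for $k+1$.

\smallskip
\emph{Step 2: moving a point toward the origin.} We claim that for every $y\in N$ with $|y|\le r_k$ there exists $\Psi\in\Lambda_0$, defined on $B(R_k/16)=B(2R_{k+1})$, with
\begin{equation}\label{eq:step}
|\Psi(y)|\le r_{k+1}\quad\text{and}\quad\|D\Psi-I\|=O(2^{-k}\lambda^2).
\end{equation}
Since $p\le1/(2n)$, we can write $-y=\sum t_qg_q'(0)$ with $\sum|t_q|=O(r_k/s_{k+1})=O(1/\lambda)$. Let $\Psi$ be the product of the maps $(g'_q)^{\lfloor t_q\rfloor}$. There are $O(1/\lambda)$ factors, so Lemma \ref{lem:product} applies. It gives the bound on $D\Psi$, and also
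\[
|\Psi(y)|\le\Bigl|y+\sum\lfloor t_q\rfloor g_q'(0)\Bigr|+O(\lambda^{-2}\eta_ks_{k+1})\le(2n+O(\lambda))s_{k+1}\le r_{k+1}.
\]

\smallskip
\emph{Step 3: correcting the $h_j$.} Apply Step 2 to $y=h_j(0)\in N$, and put $h_j'=\Psi h_j$. This map is defined on $B(R_{k+1})$ and $|h_j'(0)|\le r_{k+1}$. Its derivative differs from that of $h_j$ by $O(2^{-k}\lambda^2)\le2^{-k-1}\lambda^{3/2}$. This gives \eqref{eq:indh} for $k+1$ and completes the induction.

\smallskip
Step 2 is now available for every $k$. Given $y\in N$ with $|y|\le r_l$, let $\Phi_l$ be the identity, and let $\Phi_{k+1}=\Psi_k\Phi_k$, where $\Psi_k$ is obtained by applying Step 2 to $\Phi_k(y)$. Then $|\Phi_k(y)|\le r_k$. Inductively, $\Phi_k$ maps $B(y,R_{k+1})$ into $B(r_k+\frac54R_{k+1})\subset B(2R_{k+1})$, so $\Phi_{k+1}$ is defined on $B(y,R_{k+1})$. The derivative bounds in \eqref{eq:step} for $k\ge l$ have sum $O(2^{-l}\lambda^2)$. Hence $\|D\Phi_k-I\|\le2^{-l}/4$, and $D\Phi_k(y)$ converges.
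\end{proof}

\end{document}
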